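\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\title{Infinite families of exotic surfaces via the invariant of tangle cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\begin{document}

\maketitle
\baselineskip 14pt

\tableofcontents

\section{Introduction}

The categorification of the Jones polynomial \cite{Kh1} is a
four-dimensional theory. An oriented surface $S$ in the four-ball,
bounded by a link $L,$ gives a homomorphism
$$ \epsilon_S: \Kh(L)\longrightarrow \Z, $$
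which up to sign depends only on the smooth isotopy class of $S$ rel
boundary \cite{Jac, Kh3, BN}. This invariant is local. In \cite{Kh2, Kh3}
tangles go to complexes of bimodules over arc rings, and tangle cobordisms
go to homomorphisms of complexes. Chen and Khovanov \cite{CK} built a
second version on subquotients of arc rings and observed that the two
versions hold the same information. In both, invariance comes from the
rigidity of invertible complexes, whose automorphisms are just signs.
These papers leave open how much smooth topology the invariant can see.

On closed connected surfaces it sees only the genus \cite{Ra, Ta}. For
surfaces with boundary the answer is quite different. Sundberg and Swann
\cite{SS} used it to tell slice discs apart, and Hayden and Sundberg
\cite{HS} showed that it detects \emph{exotic} pairs, that is, surfaces
which are topologically but not smoothly isotopic. Ren and Willis
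\cite{RW}, using the skein lasagna modules of \cite{MWW}, then gave the
first proof free of analysis that exotic pairs of compact orientable
4-manifolds exist. Nahm \cite{Na} obtained contractible pairs as
exteriors of exotic discs.

What sets dimension four apart, however, is that one compact topological
object can have \emph{infinitely many} smooth forms. For surfaces this was
shown by Fintushel and Stern \cite{FS} with Seiberg--Witten theory, and in
the four-ball by Juh\'asz, Miller and Zemke \cite{JMZ} with link Floer
homology. Both proofs find an Alexander polynomial inside an invariant with
values in a module over a group ring. The group $\Kh(L)$ is finitely
generated, so $\epsilon_S$ can separate an infinite family only if its
integer values are unbounded. We know of no earlier infinite exotic family
that it separates. Roll-spinning, a natural source of candidates, is not
detected \cite{Yo}. Automorphisms of $\Kh(L)$ induced by loops of links
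were recently studied in \cite{CFNT}.

The aim of this paper is to show that the invariant of tangle cobordisms
does reach this phenomenon. We prove the following.

\begin{itemize}
\item For every $g\ge 1$ there is a hyperbolic knot bounding infinitely many
surfaces of genus $g$ which are topologically isotopic rel boundary and
whose invariants $\pm\epsilon_S$ are pairwise distinct. No two of them are
related by a diffeomorphism of the four-ball (Theorem~\ref{thm-surfaces}).

\item The exteriors of infinitely many of these surfaces are homeomorphic and
pairwise non-diffeomorphic. One blow-up gives a compact simply connected
4-manifold with $b_2=2$ and infinitely many smooth structures
(Theorem~\ref{thm-manifolds}).
\end{itemize}

No gauge theory or Floer homology is used. To our knowledge this is the
first such proof that a compact 4-manifold has infinitely many smooth
structures. The existence of infinite exotic families is, as we said,
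known by analytic methods. What is new here is that Khovanov homology
detects them, and the mechanism by which it does so.

The mechanism is a loop of links. Tie a small trefoil into one component of
a link and slide it once around. The complex of a trefoil is almost as rigid
as that of a braid, and this forces the induced map to be unipotent up to
signs, of the form $1+2\xi\eta$ (Proposition~\ref{prop-slide}). We insert
the $n$-th power of this loop into a surface, along a curve $J.$ If $J$ has
a Legendrian representative with large enough Thurston--Bennequin number,
the invariant of the surface grows linearly in $n$
(Theorem~\ref{thm-linear}). If $J$ is topologically slice and untwisted,
even powers of the loop do not change the topological isotopy class
(Theorem~\ref{thm-top}). Whitehead doubles meet both conditions. Integer
coefficients are essential, since our loop acts trivially modulo $2.$

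Several ingredients come from earlier work. The operator $\xi$ is built
from the dot-sliding homotopies of \cite{HN}, and is the perturbation used
by Batson and Seed \cite{BS}. Complexes with one exterior variable for each
base point appear in \cite{BLS}. Our formula is an analogue of those of
Sarkar \cite{Sa} and Zemke \cite{Ze} in link Floer homology, and sliding one
connected summand along another underlies Gompf's corks \cite{Go}. A
topological slice disc is used in \cite{JMZ} to undo a rim surgery, much as
we use one here. The removal of boundary symmetries follows the idea of
Akbulut and Ruberman \cite{AR}, and the passage from surfaces to their
exteriors follows Nahm \cite{Na}.

Our construction needs an essential curve on the surface. It applies to
annuli, but we do not know whether $\epsilon_S$ can separate infinitely
many discs with a common boundary.

\section{Complexes of tangles and maps of cobordisms}

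We work over $\Z.$ Let $\cA=\Z[X]/(X^2),$ with trace $\varepsilon(1)=0,$
$\varepsilon(X)=1$ and comultiplication
$\Delta(1)=1\otimes X+X\otimes 1,$ $\Delta(X)=X\otimes X.$ We put $1$ in
degree $1$ and $X$ in degree $-1,$ as in \cite{BN, Ng}; the convention of
\cite{CK} is the opposite one. The symbol $\{k\}$ raises degrees by $k.$

A diagram $D$ of an oriented tangle has a complex $\cF(D)$ in the category of
flat tangles and dotted cobordisms \cite[Section 11.2]{BN}, or, what is the
same, a complex of graded projective modules over an arc ring. A positive
crossing contributes its oriented smoothing (the $0$-smoothing) in
cohomological degree $0$ with shift $\{1\},$ and its $1$-smoothing in degree
$1$ with shift $\{2\}.$ For a link, $\cF(D)$ is a complex of graded abelian
groups with cohomology $\Kh^{i,j},$ where $i$ is the cohomological degree.
A point $p$ of $D$ away from the crossings gives a chain map $X_p$ of
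bidegree $(0,-2),$ multiplication by $X$ at $p.$

Identify the four-ball, minus one boundary point, with
$\R^3\times[0,\infty).$ An oriented surface $S\subset B^4$ with boundary $L$
is then presented by a movie that starts at $L$ and ends with the empty
link. We will use four known facts.

\begin{itemize}
\item[(F1)] A movie of a tangle cobordism induces a chain map, which up to
homotopy and sign depends only on the isotopy class of the cobordism rel
boundary \cite{Kh3, BN}. For links it has bidegree $(0,\chi).$ These maps
are compatible with gluing of tangles. In particular, if a movie takes
place outside a disc $U$ in the plane, its map commutes with $X_p$ for
$p\in U$ and respects the decomposition of the complex according to
smoothings of the crossings in $U.$

\item[(F2)] The cobordism that resolves a positive crossing induces, up to
sign, the projection onto the $0$-smoothing \cite{Pl}. Hence, if $S$ is the
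standard Seifert surface of a positive braid closure, pushed into $B^4,$
then labelling each Seifert circle by $X$ gives a cycle of bidegree
$(0,-\chi(S))$ on which $\epsilon_S=\pm 1.$

\item[(F3)] If an oriented link $L$ has a Legendrian representative with
Thurston--Bennequin number $\tb,$ then $\Kh^{i,j}(L)=0$ whenever
$j-i<\tb$ \cite{Ng}.

\item[(F4)] If $C$ is a ribbon concordance from $K_0$ to $K_1$ (it has only
births and saddles) and $\overline{C}$ is its reverse, then $\overline{C}$
induces a surjection $\Kh(K_1)\to\Kh(K_0)$ \cite{LZ}.
\end{itemize}

The next lemma is well known, see \cite{HS}.

\begin{lemma}\label{lemma-diffeo}
If a diffeomorphism $h$ of $B^4$ is the identity near the boundary, then
$\epsilon_{h(S)}=\pm\epsilon_S.$
\end{lemma}
\emph{Proof:} Choose an isotopy $k_t$ of $B^4,$ fixed near the boundary, with
$k_0=\mathrm{id}$ and such that $k_1$ takes the support of $h$ into a small
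ball disjoint from $S.$ The surfaces $k_thk_t^{-1}(S)$ form an isotopy rel
boundary from $h(S)$ to $S.$ $\square$

\section{Sliding a trefoil along a link}

Let $I$ be the trivial $(1,1)$-tangle, $B$ the right-handed trefoil as a
$(1,1)$-tangle, and $\overline{B}$ its reflection. Closing up one strand in
the complex of the braid $\sigma^3$ gives the familiar homotopy equivalences
\begin{align*}
\cF(B)&\simeq I\{2\}\oplus \cC, &
\cC&=\bigl(I\{6\}\stackrel{2X}{\longrightarrow} I\{8\}\bigr),\\
\cF(\overline{B})&\simeq I\{-2\}\oplus \overline{\cC}, &
\overline{\cC}&=\bigl(I\{-8\}\stackrel{2X}{\longrightarrow} I\{-6\}\bigr).
\end{align*}
The first summands sit in cohomological degree $0,$ the complex $\cC$ in
degrees $2,3,$ and $\overline{\cC}$ in degrees $-3,-2.$ We fix these
equivalences once and for all.

For a point $p$ on a diagram $D,$ let $D_p$ be $D$ with a small copy of $B$
tied in at $p.$ Then
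\begin{equation}\label{eq-split}
\cF(D_p)\simeq \cF(D)\{2\}\oplus \cF(D)[\eta].
\end{equation}
Here $\eta$ is an odd variable of bidegree $(1,2),$ with $\eta^2=0,$ which
anticommutes with odd operators. The second summand has differential
$d+2X_p\eta$ and an overall shift by $(2,6).$

\begin{lemma}\label{lemma-rigid}
Let $T$ be a single arc or a single crossing, and $p$ a point of $T$ near an
endpoint. Every grading-preserving homotopy self-equivalence of $\cF(T_p)$
is homotopic to a map that acts by a sign on each summand of
(\ref{eq-split}).
\end{lemma}
\emph{Proof:} The complex of a crossing is invertible under composition of
tangles, so we can replace $T$ by one or two parallel arcs. The two summands
then occupy disjoint cohomological degrees, and there are no maps between
them. A degree zero endomorphism of parallel arcs is an integer. A chain
endomorphism of the second summand is thus a pair of integers, and they are
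equal because $2X_p\neq 0.$ The endomorphism ring is $\Z\times\Z,$ and its
units are as claimed. $\square$ \vspace{0.1in}

Suppose that $p$ lies on a closed component of a link diagram $D.$ Travel
once around this component, starting at $p_0=p.$ We pass through crossings
$z_1,\dots,z_r,$ each self-crossing being met twice, and $r$ is even. Let
$p_k$ be a point just after the $k$-th passage, so that we may take $p_r=p.$
For a crossing $z,$ the saddle from its $1$-smoothing back to its
$0$-smoothing defines, with the usual sign rule, an odd operator $s_z$ on
$\cF(D)$ of bidegree $(-1,-2).$ The neck-cutting relation gives
\begin{equation}\label{eq-homotopy}
d\,s_{z_k}+s_{z_k}\,d=X_{p_{k-1}}+X_{p_k}.
\end{equation}
Set
$$\xi=\sum_{k=1}^r(-1)^{k-1}s_{z_k}.$$
By (\ref{eq-homotopy}), $\xi$ anticommutes with $d.$ It commutes with all
the maps $X_q.$

Call a loop of links based at $D_p$ a \emph{sliding loop} if the small
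trefoil travels once around its component, turning about the strand any
number of times, while the rest of the link stays fixed. The trace of the
loop is a cobordism from $D_p$ to itself.

\begin{prop}\label{prop-slide}
Up to homotopy, a sliding loop acts by $\pm 1$ on the first summand of
(\ref{eq-split}) and by $\pm(1+2\xi\eta)$ on the second.
\end{prop}
\emph{Proof:} Up to homotopy of loops, a sliding loop is a composition of
planar isotopies, passages of the trefoil through $z_1,\dots,z_r,$ and full
turns of the trefoil about its strand. A full turn is an isotopy of the
tangle $B,$ and by Lemma~\ref{lemma-rigid} it acts by signs.

For $0\le k\le r$ let $M_k$ be $\cF(D)[\eta]$ with differential
$d_k=d+2(-1)^kX_{p_k}\eta.$ Substituting $(-1)^k\eta$ for $\eta$ identifies
$M_k$ with the second summand of $\cF(D_{p_k}),$ and $M_r=M_0.$ Put
$$f_k=1+2(-1)^{k-1}s_{z_k}\eta .$$
This map preserves the bigrading and is invertible. Furthermore,
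$$d_kf_k-f_kd_{k-1}=
2(-1)^{k-1}\bigl(ds_{z_k}+s_{z_k}d-X_{p_k}-X_{p_{k-1}}\bigr)\eta=0,$$
so $f_k$ is an isomorphism of complexes $M_{k-1}\to M_k.$

The same formulas make sense for the one-crossing tangle $T$ around $z_k.$
There $\mathrm{id}\oplus f_k$ is an equivalence
$\cF(T_{p_{k-1}})\to\cF(T_{p_k}).$ The isotopy that carries the trefoil
through the crossing induces another one. By Lemma~\ref{lemma-rigid} the two
agree up to homotopy and a sign on each summand, and by (F1) this remains
true inside $D.$ Finally, $f_r\cdots f_1=1+2\xi\eta,$ since $\eta^2=0.$
$\square$ \vspace{0.1in}

Now take two points $p,q$ on $D,$ and let $D^{\#}$ be $D$ with $B$ tied in
at $p$ and $\overline{B}$ at $q.$ The complex $\cF(D^{\#})$ is homotopy
equivalent to a sum of four complexes. We will only need the summand that
comes from $\cC\otimes\overline{\cC},$ namely
\begin{equation}\label{eq-two}
\cF(D)[\eta,\zeta],\qquad \mbox{with differential}\quad
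d+2X_p\eta+2X_q\zeta .
\end{equation}
Here $\zeta$ is a second odd variable of bidegree $(1,2).$ An element $m$
of bidegree $(i,j)$ in $\cF(D)$ has bidegree $(i-1,j-2)$ in (\ref{eq-two}),
so that $\eta m$ and $\zeta m$ have bidegree $(i,j).$ If $q$ is not on the
component of $p,$ Proposition~\ref{prop-slide} applies with $\overline{B}$
as a part of the diagram. The crossings of $\overline{B}$ do not occur in
$\xi,$ so a sliding loop acts on (\ref{eq-two}) by $\pm(1+2\xi\eta).$

The two trefoils can be cancelled. The identity cobordism of $I$ is a flat
rectangle. Given an arc $\kappa$ in it with ends on the initial or final
frames, tie $B$ into every short segment normal to $\kappa.$ When $\kappa$
is a cap or a cup we obtain cobordisms
$$\ev: B\overline{B}\longrightarrow I,\qquad
\coev: I\longrightarrow \overline{B}B.$$
Straightening a zigzag arc shows that the composition
$B\to B\overline{B}B\to B$ of $\coev$ and $\ev$ is isotopic to the identity.

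\begin{lemma}\label{lemma-ev}
There is an integer $c\ne 0$ such that $\ev$ acts on the summand
$\cC\otimes\overline{\cC}=I[\eta,\zeta]$ by
$$m_0+\eta m_1+\zeta m_2+\eta\zeta m_3\longmapsto c\,(m_1-m_2).$$
\end{lemma}
\emph{Proof:} The map has bidegree $(0,0).$ Only the terms $\eta I$ and
$\zeta I$ lie in cohomological degree $0,$ and they carry no grading shift,
so the map sends them to $I$ by integers $c$ and $c'.$ It kills the boundary
$2X(\eta+\zeta),$ hence $c'=-c.$ It also vanishes on $\cC\otimes I\{-2\},$
which lies in degrees $2$ and $3.$ If $c=0,$ then $\ev$ vanishes on
$\cC\otimes\cF(\overline{B}),$ and the zigzag isotopy shows that the identity
of $\cC$ is null-homotopic. This is false. $\square$

\section{The surfaces $F_n$ and their invariants}

Fix a knot $J$ and an integer $f$ such that
\begin{equation}\label{eq-tb}
J \mbox{ has a Legendrian representative with } \tb=f+1.
\end{equation}
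Let $A_k\subset \R^3$ be the annulus with core $J$ and framing $k.$ We
orient $\partial A_k$ as a boundary, so its two components have linking
number $-k.$ Fix also $g\ge 0.$ If $g=0,$ set $G_k=A_k.$ If $g\ge 1,$ let
$G_k$ be obtained from $A_k$ by plumbing a positive Hopf band and taking the
boundary sum with $g-1$ Seifert surfaces of the right-handed trefoil. In
this case $G_k$ has genus $g,$ and its boundary is the connected sum of the
positive $k$-twisted Whitehead double of $J$ and $g-1$ trefoils. Write
$$A=A_f,\qquad G=G_f,\qquad G'=G_{f+1},\qquad e=-\chi(G),$$
and let $G''$ be the result of cutting $G$ across the annulus $A,$ away from
the other bands. Then $-\chi(G'')=e-1.$ The surface $G''$ is a disc when
$g=0,$ and otherwise it is isotopic to the standard Seifert surface of the
positive braid $\sigma_1^2\sigma_2^3\cdots\sigma_g^3.$

\begin{lemma}\label{lemma-vanish}
$\Kh^{i,j}(\partial G)=\Kh^{i,j}(\partial G')=0$ for $j-i<e.$
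\end{lemma}
\emph{Proof:} Let $k$ be $f$ or $f+1.$ By (\ref{eq-tb}) and stabilization,
$J$ has a Legendrian representative with $\tb=k.$ Together with its vertical
push-off, oriented oppositely, it represents $\partial A_k$ and has
$\tb=k+k-2k=0.$ Inserting a positive clasp gives the Legendrian Whitehead
double, with $\tb=1,$ see \cite{Ru, AM}. Each connected sum with a
right-handed trefoil of $\tb=1$ adds $2.$ So $\partial G_k$ has a
representative with $\tb=e,$ and (F3) applies. $\square$ \vspace{0.1in}

Draw $A$ as a thin band along a diagram of $J,$ and choose a diagram $D$ of
$\partial G$ with three disjoint discs marked in the plane.
\begin{itemize}
\item In the first disc $D$ consists of the two parallel edges of the band.
We pick opposite points $p$ and $q$ on these edges.

\item In the second disc the band makes a full twist, with two positive
crossings $c_1,c_2.$ Removing this twist gives a diagram of $\partial G'.$

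\item The third disc contains the additional bands of $G.$ Removing them
gives a diagram $E$ of $\partial A.$
\end{itemize}
The points $p$ and $q$ lie on different components of $E.$ Parametrize a
solid torus $V$ around $J$ as $S^1\times D^2$ so that $A$ is the product of
$S^1$ and a segment. Let $\gamma$ be the sliding loop of $E^{\#}$ that
rotates the component of $p,$ with its trefoil, once in the $S^1$ direction.

For $n\ge 0$ define a surface $F_n\subset B^4$ by the following movie, which
starts at $D^{\#}.$
\begin{enumerate}
\item Cut the additional bands and retract them, arriving at $E^{\#}.$
\item Run the loop $\gamma$ $n$ times.
\item Resolve $c_1$ and $c_2,$ and cap off the small circle that appears
between them. This cuts $A$ into a long strip.
\item Retract the strip along itself into the first disc. What remains is a
round circle carrying $B$ and $\overline{B}.$
\item Apply $\ev$ and cap off the circle.
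\end{enumerate}
All $F_n$ are diffeomorphic to $G$ as abstract surfaces and have the same
boundary $D^{\#}.$ Steps 2--5 take place inside $V.$

Steps 1, 3 and 4 do not touch the trefoils, and make sense without them.
Denote by
$$\sigma:\cF(D)\longrightarrow\cF(E),\qquad \lambda:\cF(E)\longrightarrow\Z$$
the chain map of step 1 and the chain map of steps 3 and 4 followed by the
trace $\varepsilon.$ Let $\xi$ be the operator on $\cF(E)$ associated with the
component of $p.$

\begin{lemma}\label{lemma-phi}
There is a cycle $\phi\in\cF(D)$ of bidegree $(1,e+2)$ with
$\lambda\xi\sigma(\phi)=\pm1.$
\end{lemma}
\emph{Proof:} Decompose $\cF(D)$ according to the smoothings of $c_1$ and
$c_2$:
$$\cF(D)=C_{00}\oplus C_{10}\oplus C_{01}\oplus C_{11}.$$
The edges of the band are oriented oppositely, so a $0$-smoothing cuts the
band and a $1$-smoothing removes a half twist. Thus $C_{10}$ is the complex of
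$\partial G''$ shifted by $(1,3),$ and $C_{11}$ is the complex of
$\partial G'$ shifted by $(2,4).$ The diagram for $C_{00}$ is that of
$\partial G''$ together with a small circle $O.$

By (F2) there is a cycle $\psi$ for $\partial G''$ of bidegree $(0,e-1)$ with
$\epsilon_{G''}(\psi)=\pm1.$ Regard it as an element of $C_{10},$ of bidegree
$(1,e+2).$ Then $d\psi$ is a cycle in the subcomplex $C_{11}.$ Its class lies
in $\Kh^{0,e-2}(\partial G'),$ which is zero by Lemma~\ref{lemma-vanish}.
Hence there is $\psi'\in C_{11}$ such that $\phi=\psi+\psi'$ is a cycle of
bidegree $(1,e+2).$

Decompose $\cF(E)$ in the same way. By (F1), $\sigma$ respects the
decompositions, and by (F2), $\lambda$ factors through the projection to the
$00$ part. Each term of $\xi$ changes the smoothing of just one crossing.
Therefore only the term at $c_1,$ applied to $\sigma(\psi),$ contributes to
$\lambda\xi\sigma(\phi).$ This term occurs exactly once in $\xi,$ because
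$c_1$ is a crossing of two different components of $E.$

The saddle $s_{c_1}$ splits off the circle $O,$ and step 3 caps it. Since
$(\mathrm{id}\otimes\varepsilon)\Delta=\mathrm{id},$ these two operations
cancel. What is left of the composition is the map of the movie that removes
the additional bands from $\partial G'',$ retracts the strip and caps the
last circle. This is a movie of $G''$ pushed into $B^4.$ So
$\lambda\xi\sigma(\phi)=\pm\epsilon_{G''}(\psi)=\pm1.$ $\square$

\begin{theorem}\label{thm-linear}
Assume (\ref{eq-tb}). There are a class $\Phi\in\Kh^{0,e}(D^{\#})$ and
integers $a,b,$ with $b\neq0,$ such that for all $n\ge0$
$$\epsilon_{F_n}(\Phi)=\pm(a+bn).$$
In particular, the invariants $\pm\epsilon_{F_n}$ are pairwise distinct for
all large $n.$
\end{theorem}
\emph{Proof:} View the cycle $\phi$ of Lemma~\ref{lemma-phi} as an element of
the summand (\ref{eq-two}), where it has bidegree $(0,e).$ Its differential
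is a cycle of bidegree $(1,e)$ in the subcomplex $N$ generated by $\eta$ and
$\zeta.$ This subcomplex is filtered, with subquotients $\eta\cF(D),$
$\zeta\cF(D)$ and $\eta\zeta\cF(D).$ Their cohomology groups in bidegree
$(1,e)$ are
$$\Kh^{1,e}(\partial G),\qquad \Kh^{1,e}(\partial G),\qquad
\Kh^{0,e-2}(\partial G).$$
All three vanish by Lemma~\ref{lemma-vanish}. So $N$ has no cohomology in
this bidegree, and $\phi$ extends to a cycle
$$\Phi=\phi+\eta\phi_1+\zeta\phi_2+\eta\zeta\phi_3 .$$

We follow $\Phi$ through the movie. Step 1 applies $\sigma$ to each
coefficient. By Proposition~\ref{prop-slide}, step 2 acts by
$$\pm(1+2\xi\eta)^n=\pm(1+2n\,\xi\eta).$$
Up to the overall sign, the coefficients of $\eta$ and $\zeta$ are now
$\sigma(\phi_1)-2n\,\xi\sigma(\phi)$ and $\sigma(\phi_2).$ Steps 3 and 4 act
on each coefficient, and step 5 is given by Lemma~\ref{lemma-ev} and the
trace. The result is
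$$\epsilon_{F_n}(\Phi)=\pm c\,\bigl(\lambda\sigma(\phi_1-\phi_2)
-2n\,\lambda\xi\sigma(\phi)\bigr).$$
Since $c\ne0$ and $\lambda\xi\sigma(\phi)=\pm1,$ the theorem follows.
$\square$ \vspace{0.1in}

Here are the two simplest cases.
\begin{itemize}
\item Let $J$ be the unknot, $f=-2$ and $g=0.$ The link $E^{\#}$ is a
$(2,4)$-torus link with a trefoil tied into one component and the mirror
trefoil into the other. The theorem shows that the loop $\gamma$ acts on
$\Kh(E^{\#})$ by an automorphism of infinite order. The rigidity of braids
used in \cite{Kh3, CK} thus fails, by an infinite amount, for a connected
sum of three alternating links.

\item Let $J$ be the positive untwisted Whitehead double of the right-handed
trefoil. The trefoil has a Legendrian representative with $\tb=0,$ so $J$ has
one with $\tb=1,$ as in the proof of Lemma~\ref{lemma-vanish}. Hence
(\ref{eq-tb}) holds with $f=0.$ This knot also has Alexander polynomial $1.$
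\end{itemize}

\section{Topological isotopy}

We need Freedman's theorem \cite[Theorems 11.7B and 9.3]{FQ} in the following
form. If a knot has Alexander polynomial $1,$ then a tubular neighbourhood
$S^1\times D^2$ of it, parametrized by the zero framing, extends to a
topological embedding of $D^2\times D^2$ in $B^4$ that meets $\partial B^4$
only in this neighbourhood.

\begin{theorem}\label{thm-top}
Suppose that $f=0$ and $J$ has Alexander polynomial $1.$ For every $n\ge 0$
there is a topological ambient isotopy of $B^4,$ fixed near the boundary,
which takes $F_0$ to $F_{2n}.$ Its final homeomorphism is a diffeomorphism
from a neighbourhood of $F_0$ onto a neighbourhood of $F_{2n}.$
\end{theorem}
\emph{Proof:} Let step 1 of the movie end at time $t_0,$ and let steps 2--5
be completed before time $t_1.$ The surfaces $F_n$ coincide up to time $t_0,$
and after that they lie in $V\times[t_0,t_1).$ Since $f=0,$ our
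parametrization of $V$ is the zero framing. By Freedman's theorem,
$V\times\{t_1\}$ extends to a copy of $D^2\times D^2$ in
$\R^3\times[t_1,\infty).$ Adding $V\times[t_0,t_1]$ to it, we get a
topological embedding
$$\iota: \mathbb{B}=D^2\times D^2\longrightarrow \R^3\times[t_0,\infty).$$
It takes $S^1\times D^2$ to $V\times\{t_0\}$ and is smooth on the collar of
$S^1\times D^2$ that maps to $V\times[t_0,t_1).$

The surfaces $S_n=\iota^{-1}(F_n)$ lie in this collar. They are smooth
surfaces in the standard ball $\mathbb{B},$ with a common boundary
$L\subset S^1\times D^2,$ and $S_n$ is obtained from $S_0$ by attaching the
trace of the loop $\gamma^n.$

Now look at $\gamma$ as a loop of links in $\partial\mathbb{B}=S^3.$ Rotation
of the first factor of $D^2\times D^2$ acts on $S^3=\R^3\cup\{\infty\}$ as
rotation about an axis. The link $L$ consists of two orbits of this action,
with a small trefoil tied into each. After a diffeomorphism that commutes
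with the rotations, the first component lies in a round ball centered on the
axis and disjoint from the second component. The loop $\gamma$ rotates the
first component by $2\pi$ inside this ball. Rotation by $4\pi$ is
null-homotopic in $SO(3),$ so $\gamma^2$ is a null-homotopic loop of links in
$\partial\mathbb{B}.$

A null-homotopy of $\gamma^{2n}$ gives an isotopy, rel boundary, from its
trace to the product cobordism. Therefore $S_0$ is carried to $S_{2n}$ by a
smooth ambient isotopy of $\mathbb{B}$ fixed near $\partial\mathbb{B}.$
Transport this isotopy by $\iota$ and extend it by the identity to the rest
of $B^4.$ The last assertion holds because $\iota$ is smooth near both $S_0$
and $S_{2n}.$ $\square$ \vspace{0.1in}

Let $J$ be the Whitehead double from the end of the previous section. By
Theorems~\ref{thm-linear} and~\ref{thm-top}, the surfaces $F_{2n},$ for large
$n,$ are topologically isotopic rel boundary and are pairwise separated by the
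cobordism invariant. For $g=0$ they are annuli. For $g\ge1$ they have genus
$g,$ and their boundary is the connected sum of the twice iterated Whitehead
double of the trefoil, $g$ right-handed trefoils and one left-handed trefoil.

\section{Smooth structures on the exteriors}

So far the boundary was held fixed. To drop this condition we pass to a knot
with few symmetries. Silver and Whitten \cite{SW} proved that for every knot
$K_0$ there is a ribbon concordance from $K_0$ to a hyperbolic knot $K.$ For
a hyperbolic knot the group $\pi_0\mathrm{Diff}(S^3,K)$ is finite, see
\cite[Chapter 10]{Ka}.

\begin{theorem}\label{thm-surfaces}
For each $g\ge1$ there are a hyperbolic knot $K$ and smooth oriented surfaces
$\Sigma_1,\Sigma_2,\ldots\subset B^4$ of genus $g$ with boundary $K$ such that
\begin{enumerate}
\item all $\Sigma_n$ are topologically isotopic rel boundary;
\item the invariants $\pm\epsilon_{\Sigma_n}$ are pairwise distinct;
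\item no two of the pairs $(B^4,\Sigma_n)$ are diffeomorphic.
\end{enumerate}
\end{theorem}
\emph{Proof:} Take the surfaces $F_{2n}$ of genus $g$ just described, and a
ribbon concordance $C$ from their boundary to a hyperbolic knot $K.$ Let
$\Sigma_n$ be $\overline{C}$ followed by $F_{2n}.$ Property 1 follows from
Theorem~\ref{thm-top}. By (F4) and Theorem~\ref{thm-linear}, property 2 holds
once finitely many $n$ are discarded.

It remains to show that each diffeomorphism class of pairs contains only
finitely many $(B^4,\Sigma_n),$ for then a subsequence has property 3.
Suppose that there are diffeomorphisms
$h_n:(B^4,\Sigma_{n_0})\to(B^4,\Sigma_n)$ for infinitely many $n.$ Two of
them, $h_m$ and $h_n,$ restrict to the same element of
$\pi_0\mathrm{Diff}(S^3,K).$ The diffeomorphism $h=h_nh_m^{-1}$ takes
$\Sigma_m$ to $\Sigma_n,$ and its restriction to the boundary is isotopic to
the identity through diffeomorphisms preserving $K.$ Both surfaces are
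products in a collar of the boundary. Inserting the isotopy into this collar,
we make $h$ the identity near the boundary. Lemma~\ref{lemma-diffeo} now
contradicts property 2. $\square$ \vspace{0.1in}

The \emph{exterior} of a surface is the complement of an open tubular
neighbourhood, with corners rounded.

\begin{lemma}\label{lemma-exterior}
Let $Z$ be a compact oriented 4-manifold with boundary $S^3,$ and let
$\Sigma,\Sigma'\subset Z$ be connected oriented surfaces of positive genus
bounded by a hyperbolic knot $K.$ If their exteriors are diffeomorphic, so
are the pairs $(Z,\Sigma)$ and $(Z,\Sigma').$
\end{lemma}
\emph{Proof:} The boundary of the exterior of $\Sigma$ is the union, along a
torus, of the exterior of $K$ and the normal circle bundle $\Sigma\times S^1.$
Both pieces are irreducible and have incompressible boundary. The first is
hyperbolic and the second is Seifert fibered, so this is the JSJ
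decomposition. The same holds for $\Sigma'.$ The JSJ decomposition is unique
up to isotopy, and so is the Seifert fibration of $\Sigma\times S^1,$ since
$\chi(\Sigma)<0$; see \cite{Jaco}. Hence a diffeomorphism of the exteriors can
be isotoped to take $\Sigma\times S^1$ to $\Sigma'\times S^1,$ fibers to
fibers. As $\mathrm{Diff}(S^1)$ deformation retracts to $O(2),$ we can also
make it linear on the fibers. It then extends over the normal disc bundles,
preserving the zero sections. $\square$ \vspace{0.1in}

For the simply connected statement below, and only for it, we use one more
result. Ren and Willis \cite[Section 6.11]{RW} extended the cobordism maps to
surfaces in $Z=B^4\#\CP^2,$ for one of the two orientations of $\CP^2.$ Write
$\widehat{S}\subset Z$ for the connected sum of a surface $S\subset B^4$ with
a projective line. The extension has the following property, on which the
examples of \cite{Na} rest.
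\begin{itemize}
\item[(F5)] If a diffeomorphism of $Z$ is the identity near the boundary and
takes $\widehat{S}$ to $\widehat{S'},$ then $\epsilon_S=\pm\epsilon_{S'}$
\cite{RW, Na}.
\end{itemize}

\begin{theorem}\label{thm-manifolds}
Let $g\ge 1$ and let $\Sigma_n$ be the surfaces constructed in
Theorem~\ref{thm-surfaces}.
\begin{enumerate}
\item The exteriors of $\Sigma_n$ in $B^4$ are homeomorphic and pairwise
non-diffeomorphic.
\item The exteriors $W_n$ of $\widehat{\Sigma}_n$ in $Z$ are homeomorphic,
simply connected, and have $b_2=2g.$ They represent infinitely many
diffeomorphism types.
\end{enumerate}
\end{theorem}
\emph{Proof:} The homeomorphisms of Theorem~\ref{thm-top} are smooth near the
surfaces, so they take tubular neighbourhoods to tubular neighbourhoods and
restrict to homeomorphisms of the exteriors. Part 1 now follows from
Lemma~\ref{lemma-exterior} and Theorem~\ref{thm-surfaces}.

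For part 2, form the connected sum with $(\CP^2,\CP^1)$ at a point of the
concordance $\overline{C},$ where our homeomorphisms are the identity. This
shows that the $W_n$ are homeomorphic. The group $\pi_1(W_n)$ is normally
generated by a meridian of $\widehat{\Sigma}_n.$ A second projective line
meets $\widehat{\Sigma}_n$ transversely in one point, so the meridian is
null-homotopic and $W_n$ is simply connected. Its boundary is connected and
$\chi(W_n)=2-(1-2g),$ which gives $b_2=2g.$

If infinitely many $W_n$ were diffeomorphic, then by
Lemma~\ref{lemma-exterior} so would be infinitely many pairs
$(Z,\widehat{\Sigma}_n).$ As in the proof of Theorem~\ref{thm-surfaces}, two
of these pairs would be related by a diffeomorphism that is the identity near
the boundary. By (F5) this contradicts the distinctness of the invariants
$\pm\epsilon_{\Sigma_n}.$ $\square$

\end{document}
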